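\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HFr}{HF_{\mathrm{red}}}

\title{A characterization of alternating knots by boundary slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Howie and Greene's characterization of alternating knots to a sharp inequality for the boundary slopes of all essential surfaces. Combining it with a lattice argument, we show that on a hyperbolic knot of genus $g$ whose Alexander polynomial is not that of a torus knot, every integral surgery of slope $|r|>4g+4$ is hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

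Howie \cite{ho} and Greene \cite{gr} found that whether a knot $K$ in $S^3$ is alternating can be read off from its \emph{spanning surfaces}, the compact connected surfaces, orientable or not, that are bounded by $K$. Writing $r(B)\in\Z$ for the boundary slope of a spanning surface $B$, we may state their result as follows.

\begin{theorem}[\cite{ho,gr}]
\label{theorem:GH}
Any two spanning surfaces $B$ and $W$ of a non-trivial knot $K$ satisfy
\[ |r(W)-r(B)| \leq -2\chi(W)-2\chi(B)+4, \]
and $K$ is alternating if and only if equality holds for some $B$ and $W$.
\end{theorem}

The left-hand side is twice the difference of the signatures of the two Gordon--Litherland pairings \cite{gl}, and the right-hand side is twice the sum of their ranks. In his characterization of almost alternating knots, Ito \cite{it} introduced the \emph{spanning surface defect} $d(K)$, which is a quarter of the smallest gap between the two sides, and showed that it is at most the alternating genus.

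Spanning surfaces account for only a few of the surfaces in the knot exterior $X_K$. Those which come from Dehn surgery, for instance, usually meet the meridian many times and carry no Gordon--Litherland pairing. Our aim is to show that Theorem \ref{theorem:GH} governs them too.

By an \emph{essential surface} we mean a compact orientable surface $S\subset X_K$ which is incompressible and boundary-incompressible, has no disk or closed component, and whose boundary slope $r(S)$ is not the meridian. Thus $r(S)\in\mathbb{Q}$. The \emph{number of sheets} $n(S)$ is the geometric intersection number of $\partial S$ with a meridian. We put
\[ x(S)=-\chi(S)/n(S), \]
and $x(B)=-\chi(B)$ for a spanning surface $B$.

\begin{theorem}
\label{theorem:main}
Let $B$ be a spanning surface of a non-trivial knot $K$, and let $S$ be an essential surface in $X_K$. Then
\[ |r(S)-r(B)| \leq 2x(S)+2x(B)+4, \]
and $K$ is alternating if and only if equality holds for some $B$ and $S$.
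\end{theorem}

We may take for $B$ a Seifert surface of minimal genus, or each member of a pair that realizes $d(K)$.

\begin{corollary}
\label{cor:slopes}
Let $K$ be a non-trivial knot of genus $g$. All essential surfaces $S$ and $S'$ in $X_K$ satisfy
\begin{enumerate}
\item[(i)] $|r(S)|\leq 4g+2+2x(S)$,
\item[(ii)] $|r(S)-r(S')|\leq 2x(S)+2x(S')+4+4d(K)$.
\end{enumerate}
\end{corollary}

The annulus of the $(2,2g+1)$-torus knot shows that (i) is sharp in every genus. Bounds of this shape were known for knots that have an essential lamination with non-meridional degeneracy slope \cite{ic2}. Ichihara and Mizushima \cite{im} proved (ii), without the last term, for Montesinos knots, using the classification of their essential surfaces. By (ii) their inequality holds for all alternating knots, and it holds for all almost alternating knots with $8$ in place of $4$.

Our main application is to Dehn surgery. Let $K(r)$ be the result of $r$-surgery on a hyperbolic knot $K$ of genus $g$. A conjecture which goes back to Teragaito \cite{te} predicts that $K(r)$ is hyperbolic when $|r|>4g$. The best published bound that we know for general knots is Ichihara's $10.05g$ \cite{ic1}. The expected coefficient $4$ has been obtained for surgeries that yield lens spaces \cite{ra} or Klein bottles \cite{ite}, and for fibered knots with right-veering monodromy \cite{ni2}.

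\begin{theorem}
\label{theorem:surgery}
Let $K$ be a hyperbolic knot of genus $g$, and let $r\in\mathbb{Q}$ satisfy $|r|>4g+4$. Then $K(r)$ is irreducible and atoroidal. If $r$ is an integer, then one of the following holds.
\begin{enumerate}
\item[(i)] $K(r)$ is hyperbolic.
\item[(ii)] $K$ is fibered, and $K(r)\cong T(r)$ for a torus knot $T$ with the same Alexander polynomial as $K$.
\end{enumerate}
\end{theorem}

Thus, for integral slopes, the conjecture holds up to the additive constant $4$ for every non-fibered knot, and for every knot whose Alexander polynomial is not that of a torus knot. Remark \ref{remark:left} lists what is still missing.

The proofs draw on both approaches to Theorem \ref{theorem:GH}. For Theorem \ref{theorem:main} we study the intersection $B\cap S$, as Howie and Ito do. When $S$ has several sheets, $B\cup S$ no longer collapses to a projection surface. In its place we find closed paths on a spine of $B$, which behave like an $n(S)$-fold version of the faces of an embedded graph, and we prove an Euler inequality for them. The Seifert fibered surgeries in Theorem \ref{theorem:surgery} provide no essential surface, and there we use definite lattices, in the manner of Greene.

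\section{Proofs}

Let $\Gamma$ be a finite connected trivalent graph, possibly with loops and multiple edges. A \emph{turn} is a pair of distinct half-edges at a vertex. An \emph{$n$-system} is a finite family $\cP$ of closed edge paths without backtracking, repetitions allowed, which altogether pass each turn at most $n$ times. They then pass each edge at most $2n$ times.

A \emph{bridge} is a separating edge. Removing it leaves two \emph{sides}, and a side that contains no bridge is an \emph{end}. We call a subgraph $X$ \emph{full} if the paths of $\cP$ that lie in $X$ generate $H_1(X;\Z_2)$.

\begin{lemma}
\label{lemma:count}
Let $\cP$ be an $n$-system on $\Gamma$ such that no side of a bridge is full. Then $\#\cP\leq n(b_1(\Gamma)+1)$, and the inequality is strict if $\Gamma$ has a bridge.
\end{lemma}

\begin{proof}
We dismantle $\Gamma$, as in an ear decomposition, and count the paths that are destroyed. First delete one edge, chosen in an end if $\Gamma$ has a bridge. This destroys at most $2n$ paths. After every deletion we repeatedly prune the vertices of degree at most one, which destroys no path. As $\Gamma$ is connected, the remaining graph $H$ is empty or has a vertex of degree two. We repeat the following steps until $H$ is empty.
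\begin{enumerate}
\item[(C)] If some vertex of degree two lies on a cycle of $H$, delete an edge at such a vertex. This lowers $b_1$ by one. It destroys at most $n$ paths, because only one turn is left at that vertex.
\item[(S)] Otherwise, delete an edge at any vertex of degree two. It is a bridge of $H$, which a closed path in $H$ passes an even number of times. So at most $n/2$ paths are destroyed.
\end{enumerate}
Step (C) occurs $b_1(\Gamma)-1$ times. When (S) occurs, each side of the deleted edge contains an end of $H$. All vertices of this end have degree three, since (C) is not available. So it is an end of $\Gamma$, and no edge of it has been deleted. In particular, if $\Gamma$ has no bridge then (S) never occurs, and we are done.

Suppose that $\Gamma$ has a bridge, and let $\ell\geq2$ be the number of ends. Each step (S) disconnects two of the $\ell-1$ ends other than the first from each other, so there are at most $\ell-2$ such steps. Let $X$ be one of these $\ell-1$ ends. No edge of $X$ is deleted until its bridge is gone, and after that $b_1(X)$ steps (C) take place in $X$. If each of them destroyed more than $n/2$ paths, each would destroy a path in $X$ that passes the deleted edge exactly once. Such a path avoids the edges deleted before, so these $b_1(X)$ paths would be independent in $H_1(X;\Z_2)$, and $X$ would be full. Hence one of the steps destroys at most $n/2$ paths, and
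\[ \#\cP\leq 2n+n(b_1(\Gamma)-1)+\frac n2(\ell-2)-\frac n2(\ell-1)<n(b_1(\Gamma)+1). \qedhere\]
\end{proof}

\begin{lemma}
\label{lemma:tight}
Assume that $\Gamma$ has no bridge and that $\cP$ is an $n$-system with $\#\cP=n(b_1(\Gamma)+1)$. Let $X$ be a connected subgraph in which two vertices $v,v'$ have degree two and all others have degree three.
\begin{enumerate}
\item[(i)] Every edge is passed by $2n$ different paths, once by each.
\item[(ii)] $X$ is full.
\item[(iii)] The $2n$ paths that enter $X$ at $v$ leave it at $v'$. If $X$ has no bridge, two of them take the same turn at $v$ if and only if they take the same turn at $v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
However we dismantle $\Gamma$, the first step must destroy exactly $2n$ paths, and every later step exactly $n$. This gives (i).

Let $H_0$ be a connected proper subgraph with all degrees at least two, such that the space $\Gamma\setminus H_0$ is connected. We show that some dismantling passes through $H_0$. Start with an edge outside $H_0$, and suppose we have reached $H\supsetneq H_0$. Since $\Gamma\setminus H_0$ is connected, some vertex outside $H_0$ has degree two in $H$. If it lies on a cycle of $H$, apply (C) there. If not, it is incident to a bridge of $H$, and the side disjoint from $H_0$ contains an end of $H$. This end has a vertex of degree two because $\Gamma$ has no bridge, and we apply (C) there.

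(ii): Take $H_0=X$. The last $b_1(X)$ steps give independent paths in $X$, as in the proof of Lemma \ref{lemma:count}.

(iii): The first statement follows from (i). If $X$ has no bridge, there are edge-disjoint arcs $P,Q\subset X$ from $v$ to $v'$, and by trivalence they meet only at their endpoints. Let $H_0$ be obtained from $\Gamma$ by removing the component of $X\setminus Q$ that contains the interior of $P$. In $H_0$ the vertices $v$ and $v'$ have degree two and lie on a cycle. Step (C) at $v$ destroys exactly $n$ paths. So all $n$ paths that enter $X$ at $v$ along $Q$ lie in $H_0$, and they leave $X$ through the only turn of $H_0$ at $v'$. The other $n$ paths must take the other turn at both vertices.
\end{proof}

We now turn these lemmas into statements about surfaces. We fix a flat structure on $\partial X_K$ and take all boundary curves and meridians to be straight. An essential surface $S$ has the following property.
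\begin{enumerate}
\item[(E)] There is no disk whose interior is disjoint from $S$ and whose boundary consists of an arc in $S$ and a spanning arc of an annulus of $\partial X_K\setminus\partial S$.
\end{enumerate}
Indeed, the arc in $S$ would cut off a disk from $S$, and the union of the two disks would compress $\partial X_K$.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Suppose that $K$ is alternating, and let $B$ and $W$ be the checkerboard surfaces of a reduced alternating diagram. They give equality in Theorem \ref{theorem:GH}. The frontier $S$ of a regular neighborhood of $W\cap X_K$ is essential \cite{au}, and it has $r(S)=r(W)$ and $x(S)=x(W)$. So equality is attained.

We prove by induction on $b_1(B)$ that the inequality holds, and that equality forces $K$ to be alternating. Put $n=n(S)$ and $\Delta=|r(S)-r(B)|$. We may assume $\Delta>0$.

\begin{claim}
\label{claim:prime}
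We may assume that $B$ is incompressible, and that no sphere meets $B$ in just one arc which cuts $B$ into two surfaces other than disks.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:prime}]
Compressing $B$ and discarding any closed component preserves $r(B)$ and lowers $b_1(B)$. So if $B$ is compressible, induction gives a strict inequality.

A sphere as in the statement gives decompositions $K=K_1\#K_2$ and $B=B_1\natural B_2$, with $r(B)=r(B_1)+r(B_2)$ and $x(B)=x(B_1)+x(B_2)+1$. If $K_2$ is trivial, then $|r(B_2)|=2|\sigma(B_2)|\leq 2b_1(B_2)$ by \cite{gl}, and both assertions follow from those for $B_1$ and $S$. The same applies if $K_1$ is trivial.

Suppose that both are non-trivial. By (E) and incompressibility, we can isotope $S$ to meet the decomposing annulus in $n$ spanning arcs. They cut $S$ into incompressible surfaces $S_i\subset X_{K_i}$ with $n$ sheets each, and
\[ r(S)=r(S_1)+r(S_2),\qquad x(S)=x(S_1)+x(S_2)+1. \]
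If $S_i$ were boundary-compressible, it would contain a boundary-parallel annulus. An outermost one has a boundary-compressing disk along a meridian away from the decomposing annulus, contrary to (E). So $S_1$ and $S_2$ are essential, and the sum of the inequalities for $(B_i,S_i)$ is the inequality for $(B,S)$. In the case of equality $K_1$ and $K_2$ are alternating, hence so is $K$.
\end{proof}

Put $B_X=B\cap X_K$. Since both surfaces are incompressible, we may assume that no circle of $B_X\cap S$ bounds a disk in either of them. The boundaries meet in $n\Delta$ points, so $B_X\cap S$ has $n\Delta/2$ arcs. By (E), all these arcs are essential in $B_X$. Cut $S$ along the arcs, and let $F$ be the number of disks among the pieces. Then $\chi(S)\leq F-n\Delta/2$, that is,
\begin{equation}
\label{eq:euler}
\Delta\leq 2x(S)+2F/n.
\end{equation}
So the inequality of the theorem will follow from
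\begin{equation}
\label{eq:faces}
F\leq n(b_1(B)+1),
\end{equation}
and equality in the theorem will imply equality in (\ref{eq:faces}).

Let $E$ be $X_K$ cut open along $B_X$. We regard it as the exterior of a regular neighborhood $V$ of $B$. Its boundary is the union of a double cover of $B_X$ and the annulus $A$ obtained by cutting $\partial X_K$ along $\partial B_X$. Let $\pi:\partial E\to B_X$ be the covering map, extended over $A$ by collapsing each meridian to its point on $\partial B_X$. For a proper arc $\gamma\subset B_X$, the circle $\pi^{-1}(\gamma)$ bounds a meridian disk of $V$ which meets $B$ in one arc.

The lifts of the arcs of $B_X\cap S$, together with $\partial S\cap A$, form a family $C$ of disjoint simple closed curves on $\partial E$. The $F$ disk pieces of $S$ contain no intersection circle, so they are disjoint disks in $E$ bounded by components of $C$.

If $B$ is a M\"obius band, take an essential arc $\gamma$ disjoint from the intersection arcs. Then $\pi^{-1}(\gamma)$ contains two meridians, so it meets $C$ in $2n$ points. Claim \ref{claim:twist} below, applied to $B_X$ cut along $\gamma$, shows that it meets every component of $C$. This gives (\ref{eq:faces}). In the case of equality, a disk in $E$ meets a meridian disk of $V$ once. Then $V$ is an unknotted solid torus, and $K$ is a $(2,q)$-torus knot, which is alternating.

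From now on let $b_1(B)\geq2$. We decompose $B_X$ into hexagons and bands, so that the intersection arcs are co-cores of bands. Let $\Gamma$ be the trivalent spine with a vertex for each hexagon and an edge for each band. Let $w_e\geq0$ be the number of intersection arcs in the band $e$, so that $\sum_e w_e=n\Delta/2$. Over a hexagon, $C$ consists of $n$ parallel arcs along each of the three sides that lie on $\partial B_X$.

\begin{claim}
\label{claim:twist}
The preimage of the band $e$ is an annulus, which $C$ meets in $2n$ spanning arcs. They are rotated by $w_e$ positions on the way from one end to the other, with the same handedness for all $e$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:twist}]
This is a form of the parity rule \cite{cgls}. Over a co-core which is not an intersection arc, $C$ has $n$ points on each of the two meridians. Consider what happens as the co-core passes an intersection arc $\gamma$. Place the band horizontally. The half turn about the vertical axis through the midpoint of $\gamma$ preserves the orientation of space and the upper side of the band. It exchanges the endpoints of $\gamma$ and reverses the direction of the band. Since $\partial S$ winds around $\partial B_X$ with the same handedness at both endpoints, $C$ leaves the two endpoints of the upper lift of $\gamma$ in opposite directions. The same holds for the lower lift.

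Thus one strand moves from the first meridian to the second over the top of the band, and one moves from the second to the first underneath. This is a rotation by one position, and its handedness depends only on the sign of $r(S)-r(B)$.
\end{proof}

It follows that the components of $C$ project to an $n$-system on $\Gamma$. Let $\cP$ consist of the $F$ paths which come from the disks. Suppose that a side $X$ of a bridge is full. The part of $\partial E$ over $X$ has genus $b_1(X)$ and one boundary component. Compressing it along $b_1(X)$ disks whose paths form a basis of $H_1(X;\Z_2)$, we get a disk in $E$. Together with the meridian disk over the bridge, it forms a sphere excluded by Claim \ref{claim:prime}. Hence Lemma \ref{lemma:count} applies. This proves (\ref{eq:faces}), and with it the inequality.

Now assume that equality holds. Then $\Gamma$ has no bridge, and by Lemma \ref{lemma:tight} (i) every component of $C$ bounds one of the disks. For any non-negative integers $w=(w_e)$, let $C(n,w)$ be the curve system that is built from the pieces over the hexagons and bands described above. We call $w$ \emph{extremal} if $\sum_e w_e=n\Delta/2$ and $C(n,w)$ has $n(b_1(B)+1)$ components, all of which bound disks in $E$. Our original $w$ is extremal.

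\begin{claim}
\label{claim:divisible}
There is an extremal $w$ all of whose entries are divisible by $n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:divisible}]
Let $w$ be extremal. Suppose that two edges $e,e'$ together separate $\Gamma$, and let $X$ be one of the two sides. By Lemma \ref{lemma:tight} (ii), we can attach $b_1(X)$ of the disks to $V$ as 2-handles so that the part of the boundary over $X$ becomes an annulus. With the annuli over $e$ and $e'$ it forms a single annulus, crossed by $2n$ parallel strands. Rotating the middle part moves all the twisting from $e'$ to $e$. This is an isotopy on the boundary of the enlarged $V$, so the curves still bound disks in $E$. Hence $w$ stays extremal when $(w_e,w_{e'})$ is replaced by $(w_e+w_{e'},0)$.

Call two edges equivalent if they are equal or together separate $\Gamma$. In a graph without bridges this is an equivalence relation. The complement of a class consists of connected subgraphs without bridges, which the edges of the class join in a cyclic chain. By the previous paragraph, we may assume that $w$ vanishes on all but one edge $e$ of each class.

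At each end of $e$, the $2n$ paths through $e$ are divided into two halves by the turn they take. Follow them around the cyclic chain from one end of $e$ to the other. The division is preserved along the edges of weight zero, and it is preserved across the subgraphs by Lemma \ref{lemma:tight} (iii). So the rotation by $w_e$ positions preserves a division of $2n$ cyclically ordered points into two consecutive halves. Therefore $n$ divides $w_e$.
\end{proof}

Write this $w$ as $nw'$. Then $C(n,w)$ consists of $n$ parallel copies of $C(1,w')$. So $C(1,w')$ has $b_1(B)+1$ components, and they bound disjoint disks in $E$. When we glue $E$ back together along $B_X$, these disks are joined along $\sum_e w'_e=\Delta/2$ arcs. The resulting surface meets each meridian once, and its boundary crosses $\partial B_X$ coherently in $\Delta$ points. It therefore extends to a spanning surface $W$ with
\[ |r(W)-r(B)|=\Delta,\qquad \chi(W)=2-\chi(B)-\Delta/2. \]
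By Theorem \ref{theorem:GH}, $K$ is alternating.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slopes}]
For (i), take $r(B)=0$ and $x(B)=2g-1$. For (ii), choose spanning surfaces with $r(W)-r(B)=2x(W)+2x(B)+4-4d(K)$. Add the upper bounds for $r(S)-r(B)$ and $r(W)-r(S')$ given by Theorem \ref{theorem:main}, and subtract this equation. Then exchange $S$ and $S'$.
\end{proof}

For Theorem \ref{theorem:surgery} we need a lemma on lattices. Let $e_1,\ldots,e_N$ be an orthonormal basis of $\Z^N$, and let $\phi$ be a real linear function with all $\phi(e_k)>0$. We call a vector $v$ \emph{simple} if $\phi(v)>0$ and $v=e_k-\sum_{l\in L}e_l$ for an index $k$ and a possibly empty set $L\not\ni k$.

\begin{lemma}
\label{lemma:claw}
There are no simple vectors $c,u_1,u_2,u_3$ with $c\cdot c=1$, $c\cdot u_i=-1$, and $u_i\cdot u_j=0$ for $i\neq j$.
\end{lemma}

\begin{proof}
Write $c=e_h$ and $u_i=e_{k_i}-\sum_{l\in L_i}e_l$, numbered so that $\phi(e_{k_1})\leq\phi(e_{k_2})\leq\phi(e_{k_3})$. Every $L_i$ contains $h$. For $i<j$ we have $k_j\notin L_i$, because $\phi(u_i)>0$. So $u_i\cdot u_j=0$ forces $k_i\in L_j$ and $L_i\cap L_j=\{h\}$. Then $k_1\in L_2\cap L_3=\{h\}$, which is impossible since $h\in L_1$.
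\end{proof}

We also use the following known results. Let $J$ be a knot of genus $g$ and $r$ a positive integer. We give a spin$^c$ structure on $J(r)$ the label $s\in\Z/r$ if it extends over the trace of the surgery so that $c_1$ takes the value $r-2s$ on a generator of $H_2$.
\begin{enumerate}
\item[(F1)] For $0\leq s\leq r$ the correction term is
\[ d(J(r),s)=\frac{(r-2s)^2-r}{4r}-2V_{\min\{s,r-s\}}, \]
where $0\leq V_s\leq\lceil (g-s)/2\rceil$ for $s<g$, and $V_s=0$ for $s\geq g$ \cite{nw,ra}.
\item[(F2)] $\HFr(J(r),s)=0$ for $g\leq s\leq r-g$. If $r\geq 2g-1$ and $V_{g-1}=0$, then $\HFr(J(r),g-1)\cong\widehat{HFK}(J,g)$. If all $V_s$ vanish, then $\chi(\HFr(J(r),s))=\sum_{i\equiv s \bmod r}t_i(J)$, where the $t_i(J)$ are the torsion coefficients of the Alexander polynomial. These are consequences of the surgery formula \cite{os3}.
\end{enumerate}

Let $Y$ be a rational homology sphere that is Seifert fibered over $S^2$ with three singular fibers. It bounds a definite plumbing along a star-shaped tree with three legs. Let $\Lambda$ be its intersection lattice, with the sign that makes it positive definite. The \emph{vertices} form a basis of $\Lambda$, in which adjacent vertices have product $-1$ and other pairs are orthogonal. All vertices except the center $c$ have square at least two. Let $1/\beta_i>1$ be the continued fraction given by the $i$-th leg. The spin$^c$ structures on $Y$ correspond to the classes of characteristic covectors of $\Lambda$ modulo $2\Lambda$.
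\begin{enumerate}
\item[(F3)] If $\xi$ is shortest in its class, then the correction term of the class is $\pm(\xi\cdot\xi-\operatorname{rank}\Lambda)/4$, with the sign of the plumbing. The group $\HFr(Y)$ lies in a single $\Z_2$-grading. If it vanishes in a class, then only one shortest $\xi$ in that class has $\xi\cdot v\neq v\cdot v$ for all vertices $v$ \cite[Theorem 1.2, Corollaries 1.4 and 1.5, Proposition 3.2]{os1}.
\item[(F4)] If $Y$ is not an L-space, then either $c\cdot c=1$, or $c\cdot c=2$ and $\beta_i+\beta_j>1$ for all $i\neq j$ \cite{ls}. In the second case $\Lambda$ does not embed in any $\Z^N$ \cite[Lemma 3.3]{ll}.
\item[(F5)] Let $\Lambda$ be a positive definite lattice of rank $k+1$ and determinant $r$. If all its characteristic covectors have square at least $k$ ($r$ even) or $k+1/r$ ($r$ odd), then $\Lambda\cong\Z^k\oplus\langle r\rangle$ \cite{ows}.
\end{enumerate}

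Let $\phi$ be a linear function which is positive on all vertices. If $\xi$ is shortest in its class and $\xi\cdot v=v\cdot v$, then $\xi-2v$ is also shortest and has a smaller value of $\phi$. So the exceptional covector in (F3) is the one that minimizes $\phi$, and we obtain the following descent property.
\begin{enumerate}
\item[(D)] Let $\xi$ be shortest in a class where $\HFr$ vanishes. If some shortest covector in this class has a smaller value of $\phi$, then $\xi-2v$ is shortest for some vertex $v$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{theorem:surgery}]
Suppose that $K(r)$ is reducible, or irreducible and toroidal. An essential sphere or torus, respectively, that meets the surgery solid torus minimally gives an essential surface $S$ with $r(S)=r$ and $x(S)\leq1$. This contradicts Corollary \ref{cor:slopes} (i).

Now let $r$ be an integer, and suppose that $Y=K(r)$ is not hyperbolic. Passing to the mirror image, we may assume that $r\geq4g+5$. By geometrization, $Y$ is Seifert fibered over $S^2$ with at most three singular fibers. If $Y$ were an L-space, then $K$ would be fibered with right-veering monodromy, and $r\leq4g$ by \cite[Theorem 1.1 and Remark 1.2]{ni2}. So $Y$ is not an L-space, and it has exactly three singular fibers.

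\begin{claim}
\label{claim:sign}
The plumbing bounded by $Y$ is positive definite.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:sign}]
Suppose that it is negative definite. Following Greene \cite{gr2}, we glue it to the trace of the surgery with reversed orientation. By Donaldson's theorem \cite{do}, the resulting closed manifold has intersection lattice $-\Z^N$. Thus $\Lambda$ has rank $N-1$, and it is the orthogonal complement of a vector $\sigma=\sum_k\sigma_ke_k$ with $\sigma\cdot\sigma=r$. We may assume that all $\sigma_k\geq0$. By (F4), $c\cdot c=1$. We will find an orthonormal basis in which $c$ and its three neighbors are simple, contrary to Lemma \ref{lemma:claw}.

A characteristic vector $\xi$ of $\Z^N$ amounts to a characteristic covector $\xi_\Lambda$ of $\Lambda$ and an integer $\xi\cdot\sigma=r-2s$, where $s$ is the label of the class of $\xi_\Lambda$. We have $\xi\cdot\xi=\xi_\Lambda\cdot\xi_\Lambda+(\xi\cdot\sigma)^2/r\geq N$, with equality exactly when $\xi\in\{\pm1\}^N$. Hence the vectors in $\{\pm1\}^N$ with a given value of $\xi\cdot\sigma$, if there are any, correspond exactly to the shortest covectors in one class.

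For $s=g$ and a shortest $\xi_\Lambda$, (F1) and (F3) give $\xi\cdot\xi=N$. Therefore $\sum_k\sigma_k=r-2g+2\delta$ for an integer $\delta\geq0$. As in McCoy's work on alternating surgeries \cite{mc}, a large slope forces many $\sigma_k$ to be equal to one. Their number is
\begin{equation}
\label{eq:ones}
m=\sum_k(2\sigma_k-\sigma_k^2)+\sum_{\sigma_k\geq3}\sigma_k(\sigma_k-2)\ \geq\ r-4g+4\delta+\sum_{\sigma_k\geq3}\sigma_k .
\end{equation}
Choose a generic linear function $\phi$ on $\Z^N$ that is positive on all vertices. Let $f_1,\ldots,f_m$ be the basis vectors with $\sigma_k=1$, in increasing order of $\phi$. We call an integer $i$ \emph{admissible} if $\delta+1\leq i\leq m-\delta-1$ and, for every $k$ with $\sigma_k\geq3$, one of the inequalities
\begin{equation}
\label{eq:window}
\phi(e_k)>\phi(f_{i+1}+\cdots+f_{i+\sigma_k}),\qquad \phi(e_k)<\phi(f_{i-\sigma_k+1}+\cdots+f_i)
\end{equation}
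makes sense and holds. These sums increase with $i$, so each $k$ rules out at most $\sigma_k$ values of $i$. By (\ref{eq:ones}), at least $r-4g-1\geq4$ values are admissible.

Fix an admissible $i$. Put $\theta=\frac12\phi(f_i+f_{i+1})$ and $\phi'(y)=\phi(y)-\theta\,\sigma\cdot y$, so that $\phi'=\phi$ on $\Lambda$. Choose $e'_k=\pm e_k$ with $\phi'(e'_k)>0$. Let $p$ and $q$ be the indices with $e'_p=-f_i$ and $e'_q=f_{i+1}$. We say that a set $I$ of indices has \emph{weight} $\sum_{k\in I}\sigma\cdot e'_k$ and \emph{height} $\sum_{k\in I}\phi'(e'_k)$. The sets $\{p\}$ and $\{q\}$ have weights $-1$ and $1$, and they have the same height. By (\ref{eq:window}), no index with odd $\sigma_k$ has a smaller height. Hence no set of odd weight has a smaller height.

Let $\xi_I=\sum_{k\in I}e'_k-\sum_{k\notin I}e'_k$. Suppose that $I$ involves at most one of $f_1,\ldots,f_i$ and at most one of $f_{i+1},\ldots,f_m$. Then the products $\xi_I\cdot f_j$ take each sign at least $\delta$ times, so $|\xi_I\cdot\sigma|\leq r-2g$. By (F2), property (D) applies to $\xi_I$. It says that if some set has the same weight as $I$ and a smaller height, then there is a vertex
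\[ v=\sum_{k\in v^+}e'_k-\sum_{k\in v^-}e'_k,\qquad \emptyset\neq v^+\subset I,\quad v^-\cap I=\emptyset. \]
The set $v^-$ has the same weight as $v^+$ and a smaller height, so $v^+$ is neither $\{p\}$ nor $\{q\}$. We apply this to the following sets.
\begin{enumerate}
\item[(a)] $I=\{k\}$, where $k\neq p,q$ and $\sigma_k\neq2$. A lower set of the same weight is $\emptyset$ if $\sigma_k=0$, is $\{p\}$ or $\{q\}$ if $\sigma_k=1$, and is given by (\ref{eq:window}) if $\sigma_k\geq3$. We get $v^+=\{k\}$.
\item[(b)] $I=\{k,p\}$ if $k$ has weight $2$, and $I=\{k,q\}$ if $k$ has weight $-2$. Here $\{q\}$, respectively $\{p\}$, is lower. We get $v^+=\{k\}$ or $v^+=I$.
\item[(c)] $I=\{p,q\}$. Here $\emptyset$ is lower. We get $v^+=I$.
\end{enumerate}
This produces $N-1$ different vertices, hence all of them.

Suppose that a vertex $v$ is not simple for the basis $(e'_k)$. Then $v^+=\{a,b\}$, where $a$ has negative weight and $b$ has positive weight. Moreover, at least one of $\sigma_a,\sigma_b$ equals one, with $e_a=f_i$ if $\sigma_a=1$ and $e_b=f_{i+1}$ if $\sigma_b=1$. Order the indices with $\sigma_k>0$ by the ratio $\phi(e_k)/\sigma_k$. Those of negative weight are the ones whose ratio is below $\theta$. So $a$ is the first index with $v\cdot e_a=-1$, and $b$ is the last index with $v\cdot e_b=1$. This description does not involve $i$. Thus $v$ determines $a$ and $b$, and therefore it determines $i$.

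We have shown that each vertex fails to be simple for at most one admissible $i$. So for some admissible $i$, all three neighbors of $c$ are simple. The unit vector $c$ is always simple, and this contradicts Lemma \ref{lemma:claw}.
\end{proof}

\begin{claim}
\label{claim:torus}
$Y\cong T(r)$ for a torus knot $T$. All $V_s$ vanish for $K$ and for $T$, and the two labels of any spin$^c$ structure agree up to sign.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:torus}]
We first determine $\Lambda$ (compare \cite{gs}). For $0\leq s<g$, (F1) gives
\[ d(Y,\pm s)\geq\frac{(r-2s)^2-r}{4r}-(g-s+1)\geq\frac{r-4g-5}{4}\geq0. \]
So the least correction term of $Y$ is $-\frac14$ if $r$ is even and $-\frac14+\frac1{4r}$ if $r$ is odd. By (F3) and (F5), $\Lambda\cong\Z^k\oplus\langle r\rangle$.

A class of characteristic covectors is determined by its value $j$ modulo $2r$ on a generator of $\langle r\rangle$. For $|j|\leq r$ its correction term is $(j^2-r)/4r$. Summing over all classes and comparing with (F1), we see that all $V_s$ vanish for $K$. Comparing class by class, we get $|j|=|r-2s|$.

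Take $s=\lfloor r/2\rfloor$. Then $\HFr(Y,s)=0$, and the shortest covectors in this class are $(\pm1,\ldots,\pm1;j)$ for one $j$ with $|j|\leq1$. Choose a generic $\phi$ that is positive on all vertices, and an orthonormal basis of $\Z^k$ on which $\phi$ is positive. Applying (D) to the covectors in which exactly one sign is positive, we find a simple vertex $e_h-\sum_{l\in L}e_l$ for each $h=1,\ldots,k$. These vertices are triangular with respect to $\phi$, so they form a basis of $\Z^k$. The one with the smallest $\phi(e_h)$ is a unit vector, so it is $c$.

By Lemma \ref{lemma:claw}, the one remaining vertex $v_0$ is adjacent to $c$. If its leg continued beyond $v_0$, the continuation would span an orthogonal summand of $\Z^k$ of determinant greater than one. So $v_0$ is a whole leg, and the other vertices form a linear plumbing of determinant one. Its boundary is $S^3$, with a Seifert fibration that has two singular fibers. The 2-handle of $v_0$ is attached along a regular fiber, which is a torus knot $T$, and the trace of this surgery carries the summand $\langle r\rangle$. Hence $Y\cong T(r)$, and the comparison of correction terms above applies to $T$ as well.
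\end{proof}

By Claim \ref{claim:torus} and (F2), $\sum_{i\equiv s}t_i(K)=\sum_{i\equiv s}t_i(T)$ for all $s$. We have $t_i(K)=0$ for $|i|\geq g$. On the other hand, $t_i(T)$ is positive for $|i|<g(T)$, equals one for $|i|=g(T)-1$, and vanishes for $|i|\geq g(T)$. Taking $s=g$ shows that $g(T)\leq g$. Therefore $t_i(K)=t_i(T)$ for all $i$, and the Alexander polynomials agree.

Finally, by (F2) and (F3), the rank of $\widehat{HFK}(K,g)$ is $t_{g-1}(T)\leq1$. It is not zero \cite{os2}, so it is one, and $K$ is fibered \cite{gh,ni1}.
\end{proof}

\begin{remark}
\label{remark:left}
Theorem \ref{theorem:surgery} falls short of the conjectured bound $4g$ in three ways. It loses the additive constant $4$. It does not treat non-integral Seifert fibered surgeries, which are conjectured not to exist on hyperbolic knots. It also leaves the alternative (ii). Claims \ref{claim:sign} and \ref{claim:torus} do not use hyperbolicity, and every positive surgery on a negative torus knot is a Seifert fibered space other than an L-space. So to exclude (ii) one has to show that these slopes characterize the torus knot among knots of the same genus.
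\end{remark}

\begin{remark}
\label{remark:pair}
In the proof of Theorem \ref{theorem:main} it is important that $B$ has only one sheet. This is what makes the $2n$ strands of $C$ run through each band without leaving it. We do not know whether the term $4d(K)$ can be removed from Corollary \ref{cor:slopes} (ii), that is, whether Theorem \ref{theorem:main} holds for two arbitrary essential surfaces.
\end{remark}

\end{document}
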